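\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\T}{\mathsf T}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}

\begin{document}

\title{Monolayer charged quantum films:\\ The cluster crystal at low density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study planar bosons with a Lennard-Jones interaction and a $1/r$ repulsion in the thermodynamic limit. Simulations of thirty atoms have indicated that such a film forms a triangular crystal of clusters. For every mass and every strength of the repulsion, we prove that as the density $\rho$ tends to zero almost all atoms bind into clusters of one size, and that these clusters are locally arranged on a triangular lattice. We obtain the energy per atom with an error $O(\rho^{3/4})$. We also prove that, at fixed small density, the $k$-body density matrix of the ground state decays exponentially unless $k$ is a multiple of the greatest common divisor of the optimal cluster sizes. When that divisor exceeds one, the atomic condensate fraction is exactly zero.
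\end{abstract}

\section{INTRODUCTION}

Matter that would otherwise condense into one large drop cannot do so once it is charged. The attraction favors growth, the Coulomb energy grows faster than the volume, and the compromise is a pattern of finite domains. This mechanism is invoked for nuclear matter and for doped holes in the cuprates \cite{ek,jks}. Wierschem and Manousakis \cite{wm} proposed a helium monolayer with an added Coulomb repulsion as a microscopic quantum model of it. Their path-integral simulations of 30 atoms show a triangular crystal of clusters, a stripe phase and a fluid. They left open whether the clusters order at zero temperature when the repulsion is weak, and whether the film is superfluid.

The closest rigorous results concern the classical liquid drop model, in which a surface tension is postulated. Frank, Lewin and Seiringer \cite{fls} found the first two terms of its low-density energy in three dimensions, in the thermodynamic limit and without a rate. The second term is the jellium energy of the largest optimal droplets. In the plane, Muratov \cite{mur} showed that the minimizers are triangular lattices of identical droplets, when the number of droplets is fixed or grows slowly. His proof uses the crystallization of point charges announced by Muratov and Simon \cite{ms}. The triangular lattice has also recently been proved universally optimal \cite{uo}, as conjectured by Cohn and Kumar \cite{ck}.

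Our goal is to derive the cluster phase from the many-body Schr\"odinger operator itself. We assume neither a surface tension nor a large mass, and we take the thermodynamic limit first. Theorem~\ref{crystal} gives the energy, the cluster size and the local triangular order. Theorem~\ref{decay} restricts off-diagonal order to groups of atoms of certain sizes. Such a rule is expected from Yang's discussion of off-diagonal long-range order \cite{yang} and from the theory of molecular superfluids \cite{rpw}. We prove it without assuming a spectral gap and with the Coulomb interaction unscreened.

\section{THE APPROACH}

We take the film to be strictly planar, with pair potential
\begin{equation}
V(x)=v(x)+\frac{\alpha}{|x|},\qquad
v(x)=4\epsilon\Bigl(\frac{\sigma^{12}}{|x|^{12}}-\frac{\sigma^6}{|x|^6}\Bigr),\qquad \alpha>0 .
\end{equation}
We also allow $v$ to be changed by a bounded radial function of finite range. Units are such that $\hbar^2/2m=1$. Fix $r_V\ge1$ so that $-\alpha/(8|x|^3)\le v(x)\le0$ for $|x|\ge r_V$.

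An isolated group of $n$ atoms has the Hamiltonian $h_n=-\sum_i\Delta_i+\sum_{i<j}V(x_i-x_j)$. Put
\[
e_n=\inf\operatorname{spec}h_n,\qquad e_*=\inf_n e_n/n\le0 .
\]
We call $n$ \emph{magic} if $h_n$ has a bound state of energy $ne_*$ after the center of mass is removed. Thus $1$ is magic exactly when $e_*=0$. We will see that the magic numbers form a finite nonempty set. Let $n_*$ be its largest element and $q$ its greatest common divisor.

The film lives on a periodic $L\times L$ square, at density $\rho=N/L^2$:
\begin{equation}
H_N=-\sum_i\Delta_i+\sum_{i<j}V_L(x_i-x_j),\qquad V_L=v_L+\alpha G_L,\qquad
G_L(x)=\frac1{L^2}\sum_{k\ne0}\frac{2\pi}{|k|}e^{ik\cdot x}.
\end{equation}
Here $G_L$ is the Ewald potential, and for any other function the subscript $L$ denotes the sum over periodic images. At bounded distances $V_L=V+O(1/L)$. Let $E(N)$ be the lowest energy and $\Psi\ge0$ the ground state. We work with labelled atoms. This does not change any lowest energy, since the potentials are symmetric and ground states are positive.

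Let $r$ be a large length. A \emph{tight cluster} is a set of a magic number of atoms, of diameter at most $r$, with all other atoms farther than $5r$ from it. Its members are called tight. Whether an atom is tight depends only on the atoms within $6r$ of it. We count
\begin{itemize}
\item $Q$, the atoms that are not tight;
\item $P_t$, the pairs at distance at most $t$;
\item $P'$, the pairs at distance at most $5r$ that are not in one tight cluster.
\end{itemize}
Positive constants $c,C$ depend only on the potential and the mass. The side $L$ is taken large after all other parameters are fixed.

We use the following tools.

\emph{Localization.} If $\sum_k\Theta_k^2=1$, then
$\langle\Phi|H|\Phi\rangle=\sum_k\langle\Theta_k\Phi|H|\Theta_k\Phi\rangle-\langle\sum_k|\nabla\Theta_k|^2\rangle_\Phi$.
For products of such partitions the errors add.

\emph{Counting.} Cover space by squares of side about $t/2$. The squares of their occupation numbers sum to at most $n+2P_t$. Hence $\sum|x_i-x_j|^{-6}$, taken over pairs farther apart than $t$, is at most $Ct^{-6}(n+P_t)$. Likewise, the number of pairs within distance $Kt$ that meet a set $\mathcal U$ of points is at most $C_K(|\mathcal U|+P_t)$.

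\emph{Smearing.} The Poisson kernel $\Pi_\ell(x)=\ell/[2\pi(|x|^2+\ell^2)^{3/2}]$ has Fourier transform $e^{-\ell|k|}$, and
\begin{equation}\label{smear}
G_L=G_L*\Pi_\ell+(u_0)_L-\frac{2\pi\ell}{L^2},\qquad
u_0=\frac1{|x|}-\frac1{\sqrt{|x|^2+\ell^2}}\ge\frac{\ell^2}{2|x|(|x|^2+\ell^2)} .
\end{equation}

\emph{Stability.} A pair potential that is bounded below, has an $|x|^{-12}$ core, and has negative part $O(|x|^{-6})$ at infinity gives a total energy of at least $-Cn$ \cite{ruelle}. Since $G_L*\Pi_1$ is bounded and positive definite, (\ref{smear}) gives $\sum_{i<j}V_L\ge-CN-CN^2/L^2$.

\emph{Universal optimality.} Let $\triangle$ be the triangular lattice of density one. Among planar configurations of density one, it minimizes the energy per point for every nonnegative completely monotone function of squared distance \cite{uo}. We need this only for Gaussians and periodic configurations, and only in Theorem~\ref{crystal}. Set
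\[
g_t(x)=\sum_{k\in\mathbb Z^2}e^{-t|x+kL|^2}-\frac{\pi}{tL^2},\qquad
\theta(u)=\sum_{p\in\triangle\setminus0}e^{-u|p|^2}-\frac\pi u .
\]
The theorem says that $K$ distinct points of the periodic square satisfy
\begin{equation}\label{uo}
\sum_{i\ne j}g_t(y_i-y_j)\ge K\theta(tL^2/K)-K\bigl(g_t(0)-1\bigr).
\end{equation}
As in \cite{ps}, we pass to the Coulomb case through $G_L=\pi^{-1/2}\int_0^\infty g_t\,t^{-1/2}dt$. We have $|\theta(u)|\le C\min(1,1/u)$, and the Madelung constant of the lattice is
\[
w_\triangle=\frac1{2\sqrt\pi}\int_0^\infty\theta(u)u^{-1/2}du\approx-1.9605 .
\]

\section{RESULTS}

\begin{theorem}\label{crystal}
Let $N\to\infty$ at fixed $\rho$, and then let $\rho\to0$. Put $a=(n_*/\rho)^{1/2}$.

(a) The ground state energy satisfies
\[
E(N)/N=e_*+w_\triangle\,\alpha\,(n_*\rho)^{1/2}+O(\rho^{3/4}).
\]
For $C\le r\le\rho^{-3/8}$, the expected fraction of atoms that are not tight is at most $C/r$.

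(b) Consider any states whose energy exceeds $E(N)$ by $o(\rho^{1/2})N$. These include the Gibbs states at temperature $T=o(\rho^{1/2}/|\log\rho|)$. If $y>0$ is not the length of a vector of $\triangle$, the mean number of other atoms within $ya$ of an atom tends to
\[
n_*\,\#\{p\in\triangle:|p|\le y\}-1 .
\]
Moreover, fix $y>0$ and $0<\delta<1/4$. For all but a vanishing expected fraction of the atoms $x_i$, there is a rotated copy of $a\triangle$ centered at $x_i$ with two properties. Every atom within $ya$ of $x_i$ is within $\delta a$ of a site. Every site within $ya$ of $x_i$ has exactly $n_*$ atoms within $\delta a$ of it.
\end{theorem}

The $k$-body density matrix of the ground state is
\[
\gamma_k(x;y)=\frac{N!}{(N-k)!}\int\Psi(x,Z)\Psi(y,Z)\,dZ ,
\]
where $x$ and $y$ each stand for $k$ positions.

\begin{theorem}\label{decay}
There are $\rho_0>0$ and $\ell_0<\infty$ with the following property. Let $N$ be large and divisible by $q$, with $N/L^2\le\rho_0$. If $q$ does not divide $k$, then for any discs $A,B$ of radius at most $D$,
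\[
\|\one_{A^k}\,\gamma_k\,\one_{B^k}\|\le C_{k,D}\,e^{-\dist(A,B)/\ell_0}.
\]
In particular, if $q\ge2$, the largest eigenvalue of $\gamma_1$ stays bounded as $N\to\infty$.
\end{theorem}

The next statement shows that clusters do form, and that $q=n_*$ is the typical case.

\begin{proposition}\label{magic}
(a) For the unmodified potential, if $\hbar^2/(m\epsilon\sigma^2)<0.268$ and $\alpha$ is small, then $e_*<0$, and so $n_*\ge2$. For helium this ratio is about $0.18$.

(b) For $D$ large and all but countably many $t\in[0,\alpha/(4D)]$, the potential $V-t\one(|x|\le D)$ has exactly one magic number.

(c) Let $\alpha_c$ be the coupling at which the unmodified potential stops being negative anywhere. If $\alpha$ is slightly below $\alpha_c$ and the mass is large enough, the only magic number is $3$.
\end{proposition}

\subsection{Bound clusters}

Let $h_n^r$ be $h_n$ with $V$ replaced by $V^r=V\one(|x|\le5r)$, either in the plane or on the periodic square. In the plane $h_n\ge h_n^r$.

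\begin{lemma}\label{cluster}
The set of magic numbers is finite and nonempty. For large $r$ and all $n$,
\begin{align}
h_n^r-ne_*&\ge P_{r_V}-Cn,\label{c1}\\
h_n^r-ne_*&\ge(cP_{5r}-Cn)/r,\label{c2}\\
h_n^r-ne_*&\ge c(Q+P')/r-Cn/r^2.\label{c3}
\end{align}
\end{lemma}

\begin{proof}
Inequality (\ref{c1}) is stability of the potential $V^r-\one(|x|\le r_V)$.

For (\ref{c2}) we use a sliding grid, as in \cite{cly,gs}. Choose a side $R\in[r,2r]$, dividing $L$ in the periodic case. Let $\chi^2$ be the indicator of $[0,R]^2$, convolved in each coordinate with $\frac\pi2\cos(\pi x)\one(|x|\le\frac12)$. Then $\chi$ is Lipschitz, and the translates of $\chi^2$ by $R\mathbb Z^2$ sum to one. Localize every atom with this partition, and average over the position of the grid. The error is at most $Cn/r$.

Atoms in the same square are within $5r$ of each other, so they contribute at least $e_*$ each. Two atoms at separation $x$ fall in different squares with probability between $c\min(1,|x|/r)$ and $C(1+|x|)/r$. Since $V\ge\alpha/(2|x|)$ beyond $r_V$,
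\[
h_n^r-ne_*\ge(cP_{5r}-CP_{r_V}-Cn)/r .
\]
Adding $C/r$ times (\ref{c1}) gives (\ref{c2}). Apply (\ref{c2}) to a magic bound state and let $r\to\infty$. This gives $cn(n-1)/2\le Cn$, so the magic numbers are bounded.

We next introduce the \emph{bond partition} at scale $t\ge r_V$. Let $\vartheta$ rise linearly from $0$ at distance $t$ to $\pi/2$ at distance $2t$. For each graph on the atoms, multiply the factors $\cos\vartheta(|x_i-x_j|)$ over its edges and the factors $\sin\vartheta(|x_i-x_j|)$ over the other pairs. The squares of these products sum to one, and the localization error is at most $CP_{2t}/t^2$. Edges are shorter than $2t$. Atoms in different components are farther apart than $t$, so they repel.

If the diameter of the configuration exceeds $2nt$, the graph is disconnected, and the repulsion is at least $\alpha/(2\diam)$. A state of $h_n$ with energy $ne_*+e$ therefore satisfies
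\begin{equation}\label{tight}
\operatorname{Prob}(2nt<\diam\le4nt)\le C_n(te+1/t).
\end{equation}
It follows that if $n$ is not magic, then for large $r$
\begin{equation}\label{gap}
h_n-ne_*\ge c_n/r\quad\text{on functions supported in }\{\diam\le r\}.
\end{equation}
Indeed, otherwise there are such functions of the relative coordinates with $r\to\infty$ and $re\to0$. Summing (\ref{tight}) over dyadic $t\in[t_0,r]$ gives $\operatorname{Prob}(\diam>2nt_0)\le C_n(re+1/t_0)$. Their kinetic energies are bounded. A subsequence thus converges in $L^2$ to a bound state of energy $ne_*$, a contradiction.

To prove (\ref{c3}), fix an integer $n_1\ge4C/c$, with the constants of (\ref{c2}). Use the bond partition at scale $t=r/(2n_1)$. There are three sources of excess energy.
\begin{itemize}
\item In a component of more than $n_1$ atoms, each atom has at least $n_1$ others within distance $r$. By (\ref{c2}), the excess is at least $c/r$ per atom and per pair within $5r$.
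\item Any other component has diameter at most $r$. Its excess is nonnegative, and by (\ref{gap}) it is at least $c/r$ unless its size is magic.
\item Each pair within $5r$ that joins two components contributes at least $\alpha/(10r)$.
\end{itemize}
A component that receives none of these contributions is a tight cluster. The total is therefore at least $c(Q+P')/r$. The localization error is at most $C(P'+n)/r^2$, which proves (\ref{c3}).

If there were no magic number we would have $Q=n$. Then (\ref{c3}) at large $r$ would contradict the definition of $e_*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{magic}]
(a) Take $\alpha=0$, and use McMillan's function \cite{mcm} $\exp[-\frac12(b\sigma/|x|)^5]$ for the relative motion of two atoms. The energy integral is a positive multiple of
\[
\frac{25}{16}\frac{\hbar^2}{m\epsilon\sigma^2}+b^{-10}-\Gamma(4/5)\,b^{-4}.
\]
At $b^{-6}=\frac25\Gamma(4/5)$ the last two terms sum to less than $-0.419$, so the integral is negative. A logarithmic cutoff at large distance gives the function compact support at arbitrarily small cost. The energy then stays negative for small $\alpha$.

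For (b) and (c) we note a uniformity. The proofs of (\ref{c1}), (\ref{c2}) and (\ref{tight}) use only the core and the bound $V\ge\alpha/(2|x|)$ beyond $r_V$. Their constants are therefore uniform over the potentials in (b), and also as the mass increases. So the magic numbers are uniformly bounded, and every magic bound state has $\operatorname{Prob}(\diam>D)\le C/D$.

(b) The function $e_*(t)$ is concave, hence differentiable off a countable set. Each magic bound state gives an affine upper bound that touches it with slope $-\langle P_D\rangle/n=-(n-1)/2+O(1/D)$. At a point of differentiability these slopes agree. For large $D$ this determines $n$.

(c) At $\alpha_c$ the potential has a single zero, at a distance $x_0$. Call a pair a bond if its length is within one percent of $x_0$. For $\alpha$ slightly below $\alpha_c$, only bonds can have negative energy, and the depth $d_0=-\min V$ is small. Every other pair within $3x_0$ costs at least a fixed $c_0>0$. Let $P''$ count these pairs, and let $\mathcal U$ be the set of atoms in them.

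By counting, at most $CP''$ bonds meet $\mathcal U$. Outside $\mathcal U$, two atoms bonded to a third are bonded to each other. The remaining bonds thus form disjoint complete graphs, and in the plane these have at most three vertices. Hence the potential energy is at least $-nd_0+(c_0-Cd_0)P''\ge-nd_0$. Equality requires a single triangle, because distinct triangles repel. A trial state concentrated near that triangle shows that $e_*\to-d_0$ as the mass grows.

Now let $n\ne3$. By compactness the potential energy exceeds $-nd_0$ by a fixed amount on $\{\diam\le D\}$. For large $D$, a magic bound state gives this set probability at least $1/2$. So $n$ is not magic when the mass is large.
\end{proof}

\subsection{Adding a cluster}

Let $n$ be magic or equal to $1$. Multiply the positive bound state by $\prod_i\chi_0(x_i/s)$, where $\chi_0$ is a smooth radial cutoff, and normalize. (For $n=1$ use the cutoff alone.) For large $s$ this gives a \emph{trial cluster} supported in $|x_i|<s$, with energy at most $e_n+C/s^2$. Its one-body probability density $\omega$ is radial. Since $\sqrt\omega\in H^1$, the function $G_L*\omega$ is continuous.

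In this subsection and in the proof of Theorem~\ref{decay}, $r$ is a large fixed number, and
\begin{equation}\label{scales}
R=s=r^2,\qquad \ell=r^3,\qquad\rho_0=r^{-8},\qquad\lambda=c/(6r),
\end{equation}
with $c$ from (\ref{c3}). Divide the periodic square into \emph{cells} of side between $r/20$ and $r/10$. Let $w$ be constant on cells, with values in $[0,1]$, and let $\|w\|$ be the sum of its values over the cells. Put
\[
Q_w=\sum_{i\text{ not tight}}w(x_i),\qquad E_w(N)=\inf\operatorname{spec}(H_N-\lambda Q_w),\qquad
\phi(z)=\alpha\sum_j(G_L*\omega)(z-x_j).
\]

The electrostatic potential $\phi$ is not bounded below uniformly in $L$. The following operator inequality replaces such a bound. The comparison with a smeared charge is the idea of Lieb's separation argument for classical Coulomb systems; see \cite{thoma}.

\begin{lemma}\label{insert}
If $N\le2\rho_0L^2$, then for every point $z$,
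\[
H_N-\lambda Q_w+n\phi(z)\ge E_w(N+n)-e_n-Cr^{-4}.
\]
Averaging over $z$ gives $E_w(N+n)\le E_w(N)+e_n+Cr^{-4}$.
\end{lemma}

\begin{proof}
Minimize the expectation of the left side over both $z$ and the state $\Xi$. Call the minimum $E'$. Minimality in $z$ gives $\langle\phi(z)\rangle\le\langle(\Pi_\ell*\phi)(z)\rangle$. By (\ref{smear}),
\[
\Bigl\langle\sum_j(u_0*\omega)_L(z-x_j)\Bigr\rangle\le4\pi\ell\rho_0 .
\]
We have $u_0*\omega\ge c/s$ on the disc of radius $3s$. The expected number of atoms within $3s$ of $z$ is therefore at most $Cs\ell\rho_0=Cr^{-3}$.

Let $\zeta$ fall linearly from $1$ at distance $2s$ from $z$ to $0$ at distance $3s$. Put $\vartheta=\frac\pi2\min(1,\sum_j\zeta(x_j))$, and localize with $\cos\vartheta$ and $\sin\vartheta$. The error is at most $Cr^{-7}$, and $\|\Xi\cos\vartheta\|^2\ge1/2$. The piece $\Xi\sin\vartheta$, once normalized, has energy at least $E'$. Hence the normalized piece $\Xi\cos\vartheta$ has energy at most $E'+Cr^{-7}$.

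That piece has no atom within $2s$ of $z$. Multiply it by the trial cluster centered at $z$. The Coulomb interaction of the new atoms with the old ones averages to $n\phi(z)$, and their interaction through $v$ is nonpositive. No old atom changes its status, so $Q_w$ does not decrease. Thus $E_w(N+n)\le E'+e_n+Cr^{-4}$.
\end{proof}

\subsection{The triangular crystal}

\begin{proof}[Proof of Theorem~\ref{crystal}]
\emph{Upper bound.} Strain $a\triangle$ by $O(a/L)$ so that it fits the periodic square, with $K\le N/n_*$ sites and $N-n_*K=O(L)$. Its Ewald energy per site tends to $w_\triangle/a$. Put on each site a trial cluster of $n_*$ atoms, here with radius $s=\rho^{-3/8}$.

The function $|x|^{-1}*\omega*\omega-|x|^{-1}$ has integral zero, and it is $O(s^2/|x|^3)$ for $|x|\ge4s$. The size of the clusters therefore changes the Coulomb energy by $O(s^2/a^3)$ per site. The interaction through $v$ between clusters is nonpositive. By Lemma~\ref{insert} with $n=1$ and $w=0$, the remaining atoms cost $O(L)$. Since $s^{-2}$ and $s^2/a^3$ are both $O(\rho^{3/4})$, the upper bound follows.

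\emph{Lower bound.} Now let $C\le r\le\rho^{-3/8}$. Write $i\not\sim j$ if $i$ and $j$ are distinct and not in one tight cluster. Put $\Gamma_t=\sum_{i\not\sim j}g_t(x_i-x_j)$, summed over ordered pairs.

We reduce to equal point charges by a random selection. In each tight cluster select at most one atom, each member having probability $1/n_*$. Select every other atom with probability $1/n_*$. Make all these choices independently. Then $\Gamma_t$ is exactly $n_*^2$ times the mean of the left side of (\ref{uo}) for the selected points. Their number has mean $N/n_*$ and variance at most $N/n_*$. Also $|g_t(0)-1|\le C\min(1,1/(tL^2))$. Hence, for every configuration,
\begin{equation}\label{deficit}
\mathcal D(t):=\frac{\Gamma_t}{n_*N}-\theta(ta^2)+\eta_L(t)\ge0 .
\end{equation}
Here $\eta_L\ge0$ does not depend on the configuration, and $\int_0^\infty\eta_L\,t^{-1/2}dt\to0$ as $L\to\infty$ by dominated convergence.

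Let $r_1$ be a large constant multiple of $r$. With $c$ from (\ref{c3}),
\[
V_L(x)-V^r(x)\ge\frac{\alpha}{\sqrt\pi}\int_0^{r_1^{-2}}g_t(x)\frac{dt}{\sqrt t}-\frac{2\sqrt\pi\,\alpha r_1}{L^2}
-\frac c{2r}\one(|x|\le5r)-\frac C{|x|^6}\one(|x|>5r).
\]
For $|x|>5r$ this follows by dropping the positive Gaussians with $t>r_1^{-2}$. For $|x|\le5r$ the left side is $O(1/L)$, while the integral term is at most $C/r_1$. Use this inequality for pairs $i\not\sim j$, and $V_L-V^r=O(1/L)$ for the other pairs. Add (\ref{c3}), and absorb the last term by counting.

The main terms combine to
\[
\frac{\alpha n_*}{2\sqrt\pi}\int_0^{r_1^{-2}}\theta(ta^2)\frac{dt}{\sqrt t}-\sqrt\pi\,\alpha r_1\rho
=w_\triangle\alpha(n_*\rho)^{1/2}+O\bigl(e^{-ca^2/r_1^2}\bigr),
\]
because the second term is the missing part of the integral of $-\pi/(ta^2)$. So every state satisfies, up to a term that vanishes as $L\to\infty$,
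\begin{equation}\label{lower}
\frac{\langle H_N\rangle}N\ge e_*+w_\triangle\alpha(n_*\rho)^{1/2}-\frac C{r^2}
+\frac cr\frac{\langle Q\rangle}N+c\int_0^{r_1^{-2}}\langle\mathcal D(t)\rangle\frac{dt}{\sqrt t}.
\end{equation}
Together with the upper bound, this proves (a).

\emph{Pair distribution.} Take $r=\rho^{-3/8}$, so that $r/a\to0$. Let $\mu([0,y])$ be the expected number of ordered pairs $i\not\sim j$ within distance $ya$, counting periodic images, divided by $n_*N$. For the states in (b), inequality (\ref{lower}) shows that $\langle\mathcal D(u/a^2)\rangle\to0$ in $L^1_{\rm loc}(0,\infty)$. In other words,
\[
\int e^{-uy^2}d\mu(y)\longrightarrow\sum_{p\in\triangle\setminus0}e^{-u|p|^2}
\]
in $L^1_{\rm loc}$. By monotonicity in $u$ the convergence is pointwise. The continuity theorem for Laplace transforms gives $\mu\to\sum_{p\ne0}\delta_{|p|}$ vaguely on $[0,\infty)$.

\emph{Local structure.} Call each tight cluster, and each remaining atom, a unit. Give unit $I$ the weight $p_I=|I|/n_*\in[1/n_*,1]$, so that $\sum_Ip_I=N/n_*$. Let $a_1$ be the nearest-neighbor distance of $a\triangle$, and let $\delta'$ be small. Call a unit crowded if another unit lies within $(1-\delta')a_1$. Call two uncrowded units neighbors if they lie within $(1+\delta')a_1$.

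By the convergence of $\mu$, the expected number of pairs of units closer than $(1-\delta')a_1$ is $o(N)$. By counting, the same holds for pairs within $(1+\delta')a_1$ that involve a crowded unit. A unit has a number $d_I\le6$ of neighbors. The limit of $\mu$ has mass $6$ on the first shell, so
\[
(6-o(1))\frac N{n_*}\le\Bigl\langle\sum_{\text{ordered neighbors}}p_Ip_J\Bigr\rangle
\le\Bigl\langle\sum_Id_Ip_I^2\Bigr\rangle\le6\,\frac N{n_*}.
\]
Hence all but $o(N)$ units have $p_I=1$ and $d_I=6$. The neighbors of such a unit lie within $C\delta'a$ of the vertices of a regular hexagon.

Uncrowded units are well separated, so only $o(N)$ of them have an exceptional unit within $(y+3)a$. Around any other unit, adjacent hexagons fit together into a patch of the triangular lattice, with error $C_y\delta'a$. The patch contains no further unit, since one would crowd a site. Taking $\delta'$ small proves the last assertion. Adding the $n_*-1$ partners inside a cluster to the count given by $\mu$ proves the first.

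\emph{Gibbs states.} We have $\langle H_N\rangle-E(N)\le TS$, where $S$ is the entropy. If $H_{\rm kin}$ is the kinetic energy, then
\[
S\le\langle H_{\rm kin}\rangle+\log\operatorname{Tr}_{\rm sym}e^{-H_{\rm kin}}\le\langle H_{\rm kin}\rangle+CN|\log\rho| .
\]
Stability gives $\langle H_{\rm kin}\rangle\le2\langle H_N\rangle+CN$. The excess energy is thus at most $CTN|\log\rho|$.
\end{proof}

\subsection{Removing atoms}

A bound on the energy per atom cannot exclude a small condensate. We need an inequality whose error is proportional to the size of the region tested, and not to $N$. Return to the scales (\ref{scales}), and call $N$ \emph{stable} if, for every $w$,
\begin{equation}\label{stable}
H_N-E(N)\ge\lambda Q_w-Cr^{-2}(1+\|w\|).
\end{equation}
Here $C$ is a fixed constant, large enough for the arguments below and independent of $r$.

We first let the particle number fluctuate. For $0<N'\le\rho_0L^2$, put
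\[
\F_w(N)=E_w(N)-Ne_*+\nu(N-N')^2,\qquad\nu=c_1/R,
\]
where $c_1$ is a small constant.

\begin{lemma}\label{remove}
We have $\min\F_w\ge\min\F_0-Cr^{-2}\|w\|$. Every minimizer of $\F_0$ is therefore stable. It also satisfies $|N-N'|\le C_2$, with $C_2$ independent of $r$.
\end{lemma}

\begin{proof}
Let $N$ minimize $\F_w$, and let $\Phi$ be the ground state of $H_N-\lambda Q_w$. Stability of the potential and Lemma~\ref{insert} show that $N=N'+O(L)$, so $N\le2\rho_0L^2$. Put $Y=2\nu(N-N')$.

\emph{Step 1: the potential.} Combine $\F_w(N+n_*)\ge\F_w(N)$ with Lemma~\ref{insert} for $n=n_*$. Test the result on $f\Phi$, with $f$ real and Lipschitz. For every $z'$ this gives
\begin{equation}\label{pot}
\langle f^2(\phi(z')+Y)\rangle_\Phi\ge-\frac CR\langle f^2\rangle_\Phi-\langle|\nabla f|^2\rangle_\Phi .
\end{equation}

\emph{Step 2: a window.} Take the function $\chi$ from Lemma~\ref{cluster}, now with side $R=r^2$. For a position $z$ and a set $S$ of $M$ labels, put
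\[
\Theta_S=\prod_{i\in S}\chi(x_i-z)\prod_{i\notin S}\sqrt{1-\chi(x_i-z)^2}.
\]
Fix a cell with center $z_0$, and define the average
\[
[\,\cdot\,]=\int dz\,R^{-2}e^{-|z-z_0|/R}\sum_S\langle\Theta_S\Phi|\cdot|\Theta_S\Phi\rangle .
\]
Let $B$ count the atoms within $7r$ of the boundary of the window. Let $P^\times$ count the pairs within $r_V$ that are split between $S$ and its complement. The weight varies by a bounded factor across a window, so
\begin{equation}\label{edge}
[B]\le\frac{Cr}R[M],\qquad[P^\times]\le\frac CR[P_{r_V}(S)],
\end{equation}
and the averaged localization error is at most $C[M]/R$.

The atoms outside $S$ have energy at least $E_w(N-M)$. Minimality of $N$ gives
\[
E_w(N-M)\ge E_w(N)-Me_*+YM-\nu M^2 .
\]
Removing $S$ changes the status only of atoms counted by $B$, so it lowers $Q_w$ by at most $Q(S)+B$. The localization formula now gives
\begin{equation}\label{window}
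\Bigl[h_M-Me_*+YM+\sum_{i\in S,\,j\notin S}V_L(x_i-x_j)\Bigr]
\le\frac CR[M]+\Bigl(\nu+\frac CL\Bigr)[M^2]+\lambda[Q(S)+B].
\end{equation}

\emph{Step 3: the interaction across the window.} Put $\kappa=\Pi_\ell*\omega$ and $U=\alpha G_L*\kappa*\omega$. The function $U$ is positive definite, and $U\le2\alpha/\ell$. As in (\ref{smear}),
\[
V_L=U+(v+\alpha u)_L-2\pi\alpha\ell/L^2,\qquad u=|x|^{-1}-|x|^{-1}*\kappa*\omega .
\]
Averaging $(|x|^2+\ell^2)^{-1/2}$ with the radial density $\omega*\omega$ changes it by at most $Cs^2(|x|^2+\ell^2)^{-3/2}$. Since $s\ll\ell$, we get $u\ge u_0/2$. Hence $v+\alpha u\ge0$ beyond $r_V$. Also $\sum_jU(x-x_j)=(\kappa*\phi)(x)$. Therefore
\[
\sum_{i\in S,\,j\notin S}V_L(x_i-x_j)\ge\sum_{i\in S}(\kappa*\phi)(x_i)-CP^\times-C\ell\rho_0M-2\alpha M^2/\ell .
\]
Apply (\ref{pot}) with $f=\chi(x_i-z)\sqrt{\kappa_L(x_i-z')}$. Integrate over $z'$, sum over $i$, and average over $z$. Convexity gives $\int|\nabla\sqrt{\kappa_L}|^2\le\int|\nabla\sqrt{\Pi_\ell}|^2=C/\ell^2$. We obtain
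\begin{equation}\label{meanpot}
\Bigl[\sum_{i\in S}\bigl((\kappa*\phi)(x_i)+Y\bigr)\Bigr]\ge-\frac CR[M].
\end{equation}

\emph{Step 4: the energy inside.} Bound $h_M-Me_*\ge0$ from below by the sum of three terms: one third of (\ref{c3}), one third of (\ref{c2}) at scale $R$, and a large multiple of $1/R$ times (\ref{c1}). The first pays for $\lambda Q(S)$ twice over. The second gives $cM^2/R$, which absorbs the other quadratic terms if $c_1$ is small. The third absorbs $P^\times$, by (\ref{edge}). Thus (\ref{window}) becomes
\[
\lambda[Q(S)]+\frac cR[M^2]\le\frac CR[M],\qquad\text{and so}\qquad\lambda[Q(S)]\le\frac CR .
\]
For a set of positions $z$ of weight at least $c$, the chosen cell lies deep inside the window. The expected number of atoms in that cell that are not tight is therefore at most $C/(\lambda R)$. Summing over cells gives $\lambda\langle Q_w\rangle_\Phi\le C\|w\|/R$. Since $\F_w(N)\ge\F_0(N)-\lambda\langle Q_w\rangle_\Phi$, the first claim follows.

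\emph{Step 5: the particle number.} Let $w=0$. Averaging (\ref{pot}) over $z'$, with $f=1$, gives $Y\ge-C/R$. For the opposite bound we may assume $N>0$. Repeat Steps 2--4 with a uniform weight in $z$. In place of (\ref{meanpot}), use $\sum_i(\kappa*\phi)(x_i)=\sum_{i,j}U(x_i-x_j)\ge0$. The result is $Y[M]\le C[M]/R$. Hence $|N-N'|\le C/(\nu R)=C_2$.
\end{proof}

\subsection{World lines and off-diagonal order}

Sample the ground state world lines at imaginary-time intervals $\tau=r^{3/2}$. This gives a stationary Markov chain $X(0),X(1),\dots$ with
\[
\mathbb E\prod_tF_t(X(t))=\langle\Psi|F_0\T F_1\T\cdots|\Psi\rangle,\qquad\T=e^{-\tau(H_N-E(N))}.
\]
A \emph{loose cluster} is a set of a magic number of atoms, of diameter at most $2r$, with all other atoms farther than $4r$ from it. An atom in no loose cluster is a \emph{defect}. A step of an atom from cell $b$ to cell $b'$ is \emph{long} if $d=\dist(b,b')\ge r/5$. Any other step moves the atom by less than $r/2$.

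We \emph{mark} space-time cells in two ways. A defect at time $t$ marks its own cell at level $t$. A long step between times $t$ and $t+1$ marks, at level $t$, all cells within distance $d$ of $b$ or $b'$.

\begin{lemma}\label{peierls}
Let $N$ be stable. The probability that a given finite set $\K$ of space-time cells is entirely marked is at most $e^{-c\sqrt r\,|\K|}$. The number of atoms in a disc of fixed radius has all moments bounded uniformly in $N$ and $L$.
\end{lemma}

\begin{proof}
\emph{A weighted bound.} Let $f\ge0$ be Lipschitz, with $f+r^2|\nabla f|^2\le C(Q_w+F)$ for a number $F\ge0$. Put $\psi_t=e^{-t(H_N-E(N))}\psi$ and $\beta_t=c_2t/r$. Then
\[
\frac12\frac d{dt}\|e^{\beta_tf}\psi_t\|^2=\Bigl\langle e^{\beta_tf}\psi_t\Bigm|\frac{c_2}rf+\beta_t^2|\nabla f|^2-H_N+E(N)\Bigm|e^{\beta_tf}\psi_t\Bigr\rangle .
\]
For $t\le\tau/2$ and small $c_2$, the first two terms sum to at most $\lambda(Q_w+F)$. By (\ref{stable}), with $\beta=c_2\sqrt r/2$,
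\begin{equation}\label{agmon}
\|e^{\beta f}\T^{1/2}\|\le\exp\bigl(C\sqrt r\,F+C(1+\|w\|)/\sqrt r\bigr).
\end{equation}
A cell holds at most $n_*$ tight atoms. We may therefore take $f=\sum_ie^{-|x_i-z_0|/r}$, with $F$ and $\|w\|$ bounded. Applying (\ref{agmon}) to $\Psi=\T^{1/2}\Psi$ gives the moment bounds.

\emph{Defects.} For a cell $b$, let $\mathcal G_b$ be the set of configurations in which every atom within $r$ of $b$ is tight. Put $f_b=\min(1,2\dist_\infty(X,\mathcal G_b)/r)$, where $\dist_\infty$ measures the largest displacement of an atom. A tight cluster remains loose when every atom moves by less than $r/2$. Hence $f_b=1$ whenever $b$ contains a defect.

The function $f_b$ depends only on the atoms within $8r$ of $b$. It vanishes on $\mathcal G_b$, and $|\nabla f_b|\le2/r$. Let $\K_t$ be the part of $\K$ at level $t$, and put $f_t=\sum_{b\in\K_t}f_b$. Then (\ref{agmon}) applies to $f_t$, with $F=0$ and $\|w\|\le C|\K_t|$. The probability that every cell of $\K$ contains a defect is at most
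\[
e^{-2\beta|\K|}\prod_t\|e^{\beta f_t}\T^{1/2}\|^2\le e^{-c\sqrt r\,|\K|}.
\]

\emph{Long steps.} Suppose that all levels of $\K$ have the same parity. Let $j(b,b')\le Cd^2/r^2$ be the number of cells of $\K_t$ marked by a step from $b$ to $b'$. Choose $\beta'=c\sqrt r$ so that $\beta'j\le d^2/(8\tau)$, and put $J=e^{\beta'j}-1$. The indicator that $\K_t$ is entirely marked by long steps is at most $e^{-\beta'|\K_t|}\prod_i(1+J(b_i,b_i'))$.

Let $\widetilde\T$ be $\T$ with this product inserted in its kernel. Expand the product over sets $S$ of labels, and over the initial and final cells of those labels. We use the Davies--Gaffney bound \cite{davies}: $\|\one_A\T\one_{A'}\|\le e^{-\dist(A,A')^2/4\tau}$ for sets $A,A'$ of configurations. Each term then has norm at most $\prod_{i\in S}J(b_i,b_i')e^{-d_i^2/4\tau}$. The Cauchy--Schwarz inequality in the sum over terms gives
\[
|\langle\psi|\widetilde\T|\psi'\rangle|\le\Bigl\|\prod_i(1+w_1(x_i))^{1/2}\psi\Bigr\|\,\Bigl\|\prod_i(1+w_1(x_i))^{1/2}\psi'\Bigr\|,
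\qquad w_1(b)=\sum_{b'}J(b,b')e^{-d^2/4\tau}.
\]
A step from $b$ that marks a cell $b''$ has $d\ge\max(r/5,\dist(b,b'')/3)$. Therefore
\[
w_1(x)\le w_2(x):=e^{-c\sqrt r}\sum_{b''\in\K_t}e^{-|x-z_{b''}|/r},
\]
where $z_{b''}$ is the center of $b''$. Since $w_2\le1$ and $|\nabla w_2|\le w_2/r$, we can apply (\ref{agmon}) to $f=\sum_iw_2(x_i)$. Here $F$ and $\|w\|$ are at most $Ce^{-c\sqrt r}|\K_t|$. We obtain
\[
\|\T^{1/2}\widetilde\T\T^{1/2}\|\le e^{C|\K_t|/\sqrt r}.
\]
The levels of the other parity supply the factors $\T^{1/2}$. So this probability is also at most $e^{-c\sqrt r\,|\K|}$.

Finally, if $\K$ is entirely marked, then at least a third of it is marked in one of three ways: by defects, by steps at even levels, or by steps at odd levels. The sum over subsets costs a factor $3\cdot2^{|\K|}$, which is absorbed for large $r$.
\end{proof}

Call two marks adjacent if their levels differ by at most one and their cells are within $10r$. A mark has at most $K_0$ adjacent cells, with $K_0$ independent of $r$. For a connected component $\mathcal C$ of marks, let $\mathcal N_t(\mathcal C)$ be the number of defects at time $t$ whose marks lie in $\mathcal C$.

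\begin{lemma}\label{charge}
Along every path, $\mathcal N_{t+1}(\mathcal C)\equiv\mathcal N_t(\mathcal C)\pmod q$.
\end{lemma}

\begin{proof}
Join two labels if they share a loose cluster at time $t$ or at time $t+1$. Let $I$ be a connected class of labels. At either time, $I$ consists of whole loose clusters and of defects. Its number of defects is thus congruent to $|I|$ at both times. It remains to show that the marks of all these defects lie in one component.

We may assume that $I$ is not one and the same cluster at both times, since then it has no defects. Take $i\in I$. If $i$ makes a long step, a connected set of marks contains both of its positions. Otherwise we claim that there is a mark, at level $t$ or $t+1$, within $3r$ of both positions.

This is clear if $i$ is a defect at either time. If it is not, it belongs to two different loose clusters at the two times. Suppose that no member of either cluster makes a long step. Then each member of one cluster is within $3r$ of atom $i$ at the other time, and so belongs to the other cluster. The two clusters would coincide. Hence some member makes a long step, and this supplies the mark.

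Joined labels are within $2r$ of each other at one of the two times. Their marks are therefore adjacent, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decay}]
\emph{Every multiple of $q$ is stable.} First let $N$ be stable. By Lemma~\ref{peierls}, a given cell starts a self-avoiding path of $n$ marks with probability at most $(K_0e^{-c\sqrt r})^n$. For large $r$, all components are therefore finite almost surely. By Lemma~\ref{charge}, each has $\mathcal N_0\equiv0$. The total number of defects is congruent to $N$, so $q$ divides $N$.

Now let $N$ be a large multiple of $q$ with $N\le\rho_0L^2$. Take $N'=N-C_2-n_*^2$, and let $N_1$ minimize $\F_0$. By Lemma~\ref{remove}, $N_1$ is stable, so it is divisible by $q$. Also $n_*^2\le N-N_1\le2C_2+n_*^2$. Every multiple of $q$ that is at least $n_*^2$ is a sum of magic numbers, by Schur's bound in the Frobenius coin problem. A bounded number of applications of Lemma~\ref{insert} gives $\F_0(N)\le\F_0(N_1)+C/r^2$. Hence
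\[
\F_w(N)\ge\min\F_0-Cr^{-2}\|w\|\ge\F_0(N)-Cr^{-2}(1+\|w\|),
\]
which is (\ref{stable}).

\emph{An open world line forces a long path of marks.} By the moment bounds, we may assume that $\dist(A,B)$ is large compared with $r$. Let $x\in A^k$ and $y\in B^k$. Run two independent chains, from $(x,Z)$ and from $(y,Z)$. Place the marks of the first at levels $0,1,\dots$, and those of the second at levels $-1,-2,\dots$. At levels $0$ and $-1$, add auxiliary marks on all cells within $8r$ of $A$ or of $B$. Let $\mathcal C$ be the component that contains the auxiliary marks of $A$.

Suppose that $\mathcal C$ does not contain those of $B$. Outside the $8r$-neighborhoods of $A$ and $B$, the two initial configurations have the same defects. These contribute equally to $\mathcal N_0(\mathcal C)$ and $\mathcal N_{-1}(\mathcal C)$. In the neighborhood of $A$, the numbers of atoms differ by $k$. A loose cluster that crosses the boundary of this neighborhood is farther than $6r$ from $A$, so it is common to both configurations. Therefore
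\[
\mathcal N_0(\mathcal C)-\mathcal N_{-1}(\mathcal C)\equiv k\not\equiv0\pmod q .
\]
By Lemma~\ref{charge}, applied to each chain, $\mathcal C$ is then infinite.

Thus $\mathcal C$ either reaches $B$ or is infinite. In both cases it contains a self-avoiding path of $n=\lfloor c\dist(A,B)/r\rfloor$ marks that are not auxiliary, starting next to the auxiliary marks of $A$. There are at most $C_DK_0^n$ possible paths.

\emph{Summation.} Write such a path as $\K_+\cup\K_-$, according to the chain. Let $p_\pm$ be the probability that $\K_\pm$ is marked, given the initial configuration. We have shown that
\[
1\le\sum_\K p_+(x,Z)\,p_-(y,Z).
\]
Insert this in $\langle f|\gamma_k|f'\rangle$, for nonnegative unit vectors $f,f'$ supported in $A^k,B^k$. Apply Cauchy--Schwarz in $x$, in $y$ and in $Z$. With $N_A,N_B$ the numbers of atoms in the discs at time zero,
\[
\langle f|\gamma_k|f'\rangle\le\sum_\K
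\mathbb E\bigl[N_A^k;\ \K_+\text{ marked}\bigr]^{1/2}\,
\mathbb E\bigl[N_B^k;\ \K_-\text{ marked}\bigr]^{1/2}.
\]
Both expectations refer to the stationary chain. One more use of Cauchy--Schwarz, with Lemma~\ref{peierls}, bounds the sum by $C_{k,D}(K_0e^{-c\sqrt r/4})^n$. For large $r$ this is the claimed decay. For $k=1$, summing the decay over a covering by unit discs bounds $\|\gamma_1\|$.
\end{proof}

\section{PHASE DIAGRAM-CONCLUSIONS}

These results describe the low-density, low-temperature edge of the phase diagram of \cite{wm}, for every $\alpha>0$ and in the thermodynamic limit. The film consists of bound clusters with local triangular order, however weak the repulsion. The cluster size $n_*$ is fixed by a few-body problem and does not depend on the density, while the spacing grows as $\rho^{-1/2}$. This differs from the trend at the higher densities of the simulations, where the spacing changed little and the clusters grew.

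When $q\ge2$, the ground state has no atomic condensate throughout an interval $0<\rho\le\rho_0$. Only groups whose size is a multiple of $q$ can have off-diagonal long-range order. By Proposition~\ref{magic}, this applies to the unmodified potential at large mass and strong repulsion. It also applies to helium with a weak repulsion, after at most an arbitrarily small change of the pair potential that removes ties between cluster sizes. If $n_*=1$, the crystal is monatomic and Theorem~\ref{decay} says nothing.

Several questions remain open. The triangular order proved here extends over any fixed number of lattice spacings as $\rho\to0$; we have not proved long-range positional order at fixed density. We have not decided whether whole clusters condense, nor computed the superfluid density. We have no numerical value for $\rho_0$, or for $n_*$ at the simulated parameters, and the stripe phase lies outside the dilute regime. Finally, Theorem~\ref{crystal} relies on the recent preprint \cite{uo} through (\ref{uo}), whereas Theorem~\ref{decay} and Proposition~\ref{magic} do not.

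\end{document}
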